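\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The limit shape and the genealogy of\\ Brunet--Derrida particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study branching Brownian motion in $\R^d$ in which only the $N$ fittest particles are kept, for a linear fitness function and an arbitrary initial configuration. We prove that the cloud of particles, rescaled by $\log N$ along the direction of motion and by $(\log N)^2$ across it, converges to an explicit half-ellipsoid. The exponent $3/2$ conjectured by Berestycki and Zhao is therefore incorrect for the transverse diameter, although we show that it is correct for the distance between two typical particles. The main step is a proof of the prediction of Brunet, Derrida, Mueller and Munier that the genealogy converges to the Bolthausen--Sznitman coalescent on the time scale $(\log N)^3$. We also show that the most recent common ancestor of the whole population has age asymptotic to $(\log N)^3\log\log N/(2\pi^2)$, and we determine the speed up to $o((\log N)^{-3})$.
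\end{abstract}

\section{Introduction}

\subsection{Main results}

Fix $d\ge1$ and a unit vector $\lambda\in\R^d$, and call $\hat x=\langle\lambda,x\rangle$ the \emph{fitness} of $x\in\R^d$. The Brunet--Derrida system with linear fitness consists of $N$ particles which obey two rules.
\begin{enumerate}[$\bullet$]
\item Particles move as independent Brownian motions, and each splits in two at rate $1$.
\item Whenever a particle splits, the least fit particle is deleted.
\end{enumerate}
We list the particles as $X_1(t),\dots,X_N(t)$ with $\hat X_1(t)\ge\dots\ge\hat X_N(t)$. The fitnesses form the one-dimensional process known as the $N$-BBM. For fixed $N$, both $\hat X_1(t)/t$ and $\hat X_N(t)/t$ converge almost surely to a constant $v_N$ (see \cite{BG,BZ}). Brunet, Derrida, Mueller and Munier \cite{BDMM0,BDMM1,BDMM2} predicted, on nonrigorous grounds, that
\begin{enumerate}[(i)]
\item $\sqrt2-v_N$ is asymptotic to $\pi^2/(\sqrt2(\log N)^2)$, with a next term of order $\log\log N/(\log N)^3$;
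\item on the time scale $(\log N)^3$, the genealogy of a sample converges to the Bolthausen--Sznitman coalescent \cite{BS}.
\end{enumerate}
B\'erard and Gou\'er\'e \cite{BG} proved the leading order in (i) for branching random walks. For the noisy FKPP equation, Mueller, Mytnik and Quastel \cite{MMQ} proved it with an error $O(\log\log N/(\log N)^3)$. Berestycki, Berestycki and Schweinsberg \cite{BBS} proved (ii) for branching Brownian motion absorbed at a fixed line, where the population size is not constant. For the $N$-BBM itself, Maillard \cite{Maillard} showed that, from a particular initial law, the position of the cloud converges to a L\'evy process on the time scale $(\log N)^3$. He left open the genealogy, general initial conditions, and longer times. Berestycki and Tough \cite{BT} identified the limit of the stationary empirical measure. To our knowledge, (ii) and the second term in (i) have remained open for the $N$-BBM.

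The multidimensional system was introduced by Berestycki and Zhao \cite{BZ}. Let $H$ be the hyperplane orthogonal to $\lambda$, let $p_H$ be the orthogonal projection onto $H$, and fix a unit vector $\lambda^\perp\in H$. Set
\[
\diam_t=\hat X_1(t)-\hat X_N(t),\qquad \diam_t^\perp=\max_{m,n}\langle X_n(t)-X_m(t),\lambda^\perp\rangle .
\]
Under an assumption on the initial configuration, they proved that at time $t=c(\log N)^3$ one has $\diam_t=O(\log N)$, while $\diam_t^\perp$ is at least of order $(\log N)^{3/2}$. They deduced this from a lower bound of order $(\log N)^3$ on the age of the most recent common ancestor, and conjectured that the exponent $3/2$ is sharp.

Our first result gives the limit shape. Here and below, limits are taken as $N\to\infty$, and \emph{the initial configuration is arbitrary}. It may be random and depend on $N$, so that all our results apply at equilibrium. Let
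\[
\mathcal C_N(t)=\left\{\left(\frac{\sqrt2\,(\hat X_n(t)-\hat X_N(t))}{\log N},\ \frac{\sqrt2\,\pi\,p_H(X_n(t)-X_1(t))}{(\log N)^2}\right):1\le n\le N\right\},
\]
and let $\cE=\{(x,z)\in[0,\infty)\times H: x^2+|z|^2\le1\}$.

\begin{thm}\label{T:shape}
Let $d\ge2$ and $t=t_N\ge(\log N)^3\log\log N$. Then $\mathcal C_N(t)\to\cE$ in probability for the Hausdorff distance. In particular,
\[
\frac{\diam_t}{\log N}\to\frac1{\sqrt2},\qquad \frac{\diam_t^\perp}{(\log N)^2}\to\frac{\sqrt2}{\pi}
\]
in probability. Moreover, for every open ball $O$ which meets $\cE$,
\begin{equation}\label{E:density}
\frac{\log\#(\mathcal C_N(t)\cap O)}{\log N}\to\sup_{(x,z)\in O\cap\cE}\left(\sqrt{1-|z|^2}-x\right)\quad\text{in probability.}
\end{equation}
\end{thm}

The exponent $2$ is already present at the times considered in \cite{BZ}: see Remark \ref{R:short}.

We turn to the genealogy. In the Bolthausen--Sznitman coalescent, when there are $n$ blocks, any given $k\ge2$ of them merge at rate $\int_0^1x^{k-2}(1-x)^{n-k}dx$. Put
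\[
c_N=\frac{(\log N)^3}{2\pi^2}.
\]
Sample $n$ distinct particles uniformly at time $t_N$. Let $\Pi_N(\tau)$ be the partition of $\{1,\dots,n\}$ according to their ancestors at time $t_N-\tau c_N$.

\begin{thm}\label{T:BS}
Let $\tau_*\in(0,\infty]$ and assume that $\liminf t_N/c_N\ge\tau_*$. Then the finite-dimensional distributions of $(\Pi_N(\tau),0\le\tau<\tau_*)$ converge to those of the Bolthausen--Sznitman coalescent on $\{1,\dots,n\}$.
\end{thm}

Given the fitnesses and the genealogy, the projections onto $H$ move as Brownian motions indexed by the genealogical tree. The differences between sampled positions are thus conditionally Gaussian, with covariances determined by the coalescence times. This shows in what sense $3/2$ is the right exponent.

\begin{cor}\label{C:bulk}
Let $d\ge2$ and $t_N/c_N\to\infty$. Up to a common translation, the projections onto $H$ of the $n$ sampled particles, divided by $\sqrt{c_N}$, converge in law to the values at the leaves of a Brownian motion indexed by the Bolthausen--Sznitman tree. In particular, for two sampled particles $X$ and $X'$,
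\[
\frac{\pi\,p_H(X-X')}{(\log N)^{3/2}}\Rightarrow\sqrt{\mathbf e}\,\mathbf g,
\]
where $\mathbf e$ is a standard exponential variable and $\mathbf g$ is an independent standard Gaussian vector in $H$.
\end{cor}

The whole population takes longer to coalesce than a sample. Let $T_N(t)$ be the age of the most recent common ancestor of all the particles alive at time $t$.

\begin{thm}\label{T:MRCA}
If $t_N\ge(\log N)^3\log\log N$, then $T_N(t_N)/(c_N\log\log N)\to1$ in probability.
\end{thm}

The proof of Theorem \ref{T:BS} also settles prediction (i).

\begin{thm}\label{T:speed}
There is a constant $c_*\in\R$ such that
\[
v_N=\sqrt2-\frac{\pi^2}{\sqrt2(\log N)^2}+\frac{3\sqrt2\,\pi^2\log\log N+c_*+o(1)}{(\log N)^3}.
\]
\end{thm}

All the proofs start from the following two-sided estimate on the least fit particle.

\begin{prop}\label{P:min}
Let $v=\sqrt{2-2\pi^2/(\log N+3\log\log N)^2}$ and $s\ge2(\log N)^2$. There is a universal constant $C$ such that, with probability tending to $1$, for all $0\le t\le(\log N)^{7/2}$,
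\[
|\hat X_N(s+t)-\hat X_N(s)-vt|\le C(\log\log N)^2\left(1+t/(\log N)^3\right).
\]
\end{prop}

\subsection{Discussion and open problems}

\emph{The method.} Maillard \cite{Maillard} follows the rare excursions of particles far ahead of the cloud, and compares the $N$-BBM with other processes through couplings which do not preserve ancestry. We avoid the analysis of these excursions. We consider the product $\prod_i(1-w)$ over all particles, where $w$ is an FKPP travelling wave whose speed is slightly subcritical, so that it changes sign. For free branching Brownian motion this product is a martingale. In the $N$-BBM its drift comes only from the deletion of the least fit particle, and is already of order $(\log N)^{-3}$. It is then enough to know the state of the system at \emph{most} times, together with an integrability estimate. Shifting $w$ by different amounts for different families and integrating over translations produces the generator of the Bolthausen--Sznitman flow.

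Several ingredients come from earlier work. Product martingales go back to McKean \cite{McKean} and Neveu \cite{Neveu}, and oscillating waves were used for survival probabilities by Derrida and Simon \cite{DS}. The strip of width $\log N+3\log\log N$, its sine eigenfunction and the moment estimates in it come from \cite{BDMM0,BBS}. Comparison with killed branching Brownian motion is used in \cite{BG,BZ,Maillard}. Writing a logarithm as an integral of exponentials is a device used in \cite{BDMM2}.

\medskip\emph{Why a half-ellipsoid?} The following heuristic guides Section \ref{S:shape}. A group of $N^y$ particles occupies a fraction $y$ of the height of the cloud. In units of time $c_N$, it therefore loses exponent at rate $(y^{-2}-1)/2$. Moving sideways at speed $u$, in the units of Theorem \ref{T:shape}, costs a further $u^2/2$. The best choice is $u^2=y^{-2}-1$, and the distance covered while the exponent falls from $1$ to $y$ is then $\sqrt{1-y^2}$. Thus the diameter is attained by very small families on their way to extinction, which a finite sample does not see.

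\medskip\emph{Open problems.} We treat only linear fitness and Brownian displacements. It is natural to expect the same results for the Euclidean fitness of \cite{BZ}, far from the origin, and for random walks with light tails. We also do not identify the fluctuations of $T_N$ or of the boundary of the cloud.

\section{Proof of Proposition \ref{P:min}}\label{S:rigid}

\subsection{Notation and moment estimates}

Throughout the proofs,
\[
L=\log N,\qquad \ell=(\log L)^2,\qquad a=L+3\log L,\qquad \omega=\pi/a,\qquad \mu=\sqrt{1-\omega^2}.
\]
Note that $e^{\mu x}\sim e^x$ for $x=O(L)$, and that $e^{\mu a}\sim NL^3$. We always assume that $N$ is large. Constants $c,C>0$ may change from line to line. Neither they nor our error terms depend on the initial configuration. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-p})$ for every $p$. We freely intersect $L^C$ such events, and shift them in time by the Markov property.

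We change scale, and give a particle $X$ the \emph{position} $\xi(t)=\sqrt2\hat X(t/2)-\mu t$ and the \emph{transverse position} $\zeta(t)=\sqrt2\,p_HX(t/2)$. The time $c_N$ becomes $L^3/\pi^2$. From now on particles carry labels $1,\dots,N$ which are not ordered. Label $i$ has a Brownian motion $B_i$ with drift $-\mu$, and a Poisson clock of rate $1/2$. When this clock rings, the leftmost particle is deleted and its label passes to a new child of $i$. Labels only jump to the right, so
\begin{equation}\label{E:right}
\xi_i(t)-\xi_i(s)\ge B_i(t)-B_i(s),\qquad s\le t.
\end{equation}
Let $j_t$ be the leftmost label and $\gamma_t$ its position. We call $x_i=\xi_i-\gamma$ the \emph{height} of $i$. Let
\[
R_t=\mu^{-1}\log\sum_ie^{\mu\xi_i(t)},\qquad\text{so that}\quad \max_i\xi_i(t)\le R_t\quad\text{and}\quad\gamma_t\le R_t-L.
\]
If deleted particles continue to move and branch, we obtain a \emph{free} branching Brownian motion containing the system. If $\gamma\le b$ during some time interval, a free descendant of the system which stays strictly above $b$ during that interval belongs to the system.

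A \emph{family} is a set of particles alive at some time, together with their descendants. Let $\cA=\frac12\partial_x^2-\mu\partial_x+\frac12$, so that $\cA(e^{\mu x}f)=\frac12e^{\mu x}(f''+\omega^2f)$. Let $\phi(t,x)$ be $C^1$ and piecewise $C^2$. By It\^o's formula, for a family $B$, the process $\sum_{i\in B}\phi(t,\xi_i(t))$ has drift
\begin{equation}\label{E:ito}
\sum_{i\in B}(\partial_t+\cA)\phi(t,\xi_i(t))-\frac N2\phi(t,\gamma_t)\one\{j_t\in B\}.
\end{equation}
The bracket of its martingale part grows at rate at most $\sum_i(\phi'^2+\phi^2)(t,\xi_i(t))+N\phi(t,\gamma_t)^2$.

We write $m_t(f)=\sum_ie^{\mu\xi_i(t)}f(\xi_i(t))$. For an interval $I$ of length $W$, let $m_t^I(f)$ be the same sum for free branching Brownian motion killed on leaving $I$. Let $s_I(x)=\sin(\pi(x-\inf I)/W)\one_I(x)$ and $\theta_W=(\omega^2-\pi^2/W^2)/2$. The many-to-one lemma gives
\begin{equation}\label{E:mean}
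\E\,m^I_t(f)=\sum_ie^{\mu\xi_i(0)}\int_Ie^{\omega^2t/2}p^I_t(\xi_i(0),y)f(y)\,dy,
\end{equation}
where $p^I$ is the Dirichlet heat kernel of $I$. In particular $e^{-\theta_Wt}m^I_t(s_I)$ is a martingale. By the sine expansion of $p^I$, for $t\ge W^2/2$,
\begin{equation}\label{E:kernel}
e^{\omega^2t/2}p^I_t(x,y)=\frac2We^{\theta_Wt}s_I(x)s_I(y)(1+\epsilon),\qquad|\epsilon|\le\tfrac12e^{-t/W^2}.
\end{equation}
Suppose that $W\le a$. Then from one particle at $x$ we have $|\E_xm_t^I(f)|\le C\|f\|_\infty e^{\mu x}$ for all $t$. Inserting this in the many-to-two formula
\[
\E_x[m^I_t(f)^2]=\E_xm^I_t(e^{\mu\cdot}f^2)+\int_0^t\E_x\sum_{i}\big(\E_{\xi_i(s)}m^I_{t-s}(f)\big)^2ds,
\]
where the sum is over the killed process, we obtain
\begin{equation}\label{E:var}
\Var m_t^I(f)\le\sum_i\E_{\xi_i(0)}[m^I_t(f)^2]\le C(1+t)\|f\|_\infty^2\,e^{\mu\sup I}\,m_0(1).
\end{equation}

\begin{lem}\label{L:strip}
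Let $3\le W\le a$, $a^2\le t\le L^3$, $1\le x'\le W-2$, and let $F\subset H$ be a Borel set. Let $\rho$ be $e^{\theta_Wt}$ times the probability that a Brownian motion in $H$, started at $0$, is in $F$ at time $t$. Start free particles at points $y_i\in[1,W-1]$, and put $S=\sum e^{y_i}$. If $S\rho^2\ge e^{W+\ell}$, then w.o.p.\ at time $t$ there are at least $S\rho e^{-x'-\ell}$ particles in $[x',x'+1]$ which have stayed in $(0,W)$ and whose transverse displacement lies in $F$.
\end{lem}

\begin{proof}
By \eqref{E:mean} and \eqref{E:kernel}, the expected number is at least $cL^{-3}S\rho e^{-x'}$. Dropping the transverse constraint increases the second moment of the contribution of each initial particle. So the variance is at most $CL^3Se^{W-2x'}$ by \eqref{E:var}. Now use Chebyshev's inequality.
\end{proof}

\subsection{The leftmost particle}

The first lemma says that $\gamma$ cannot fall quickly.

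\begin{lem}\label{L:drop}
There is $r_0>0$ such that w.o.p.\ the following holds for all $t\le L^4$, $r\le r_0$ and $y\in\R$. Suppose that either $\gamma_t\ge y$, or $r\ge L^{-10}$ and at most $rN/100$ particles are below $y$ at time $t$. Then $\gamma_{t+r}\ge y-10r^{1/3}-1/L$.
\end{lem}

\begin{proof}
Consider dyadic numbers $\rho\in[L^{-11},r_0]$ and integers $0\le k\le2L^4/\rho$. Let $n_i$ be the maximal number of disjoint subintervals of $[k\rho,(k+9)\rho]$ over which $B_i$ falls by $\rho^{1/3}$. It has a geometric tail, with $\P(n_i\ge1)=o(\rho)$ as $\rho\to0$. If $r_0$ is small, Chebyshev's inequality shows that w.o.p., for all such $\rho$ and $k$, we have $\sum_in_i\le\rho N/1000$, and at least $\rho N/4$ different clocks ring in $(k\rho,(k+1)\rho]$. Also, w.o.p.\ no $B_i$ falls by $1/L$ within a time $L^{-10}$ before time $2L^4$. We work on these events.

Let $r\ge L^{-10}$ and $\eta=r^{1/3}$. We claim that $\gamma_s\ge y-2\eta$ for some $s\in[t+r/2,t+r]$. Suppose not. Take $\rho\in(r/8,r/4]$ and define the $n_i$ using nine dyadic intervals which cover $[t,t+r]$. Call $i$ bad if $\xi_i(t)<y$ or $n_i\ge1$. The number $n$ of bad labels is at most $rN/100+\sum n_i$. By \eqref{E:right}, good labels stay above $y-\eta$. At least $rN/32-n$ of them ring during $(t+r/2,t+r]$, and each ring moves a bad label from at most $y-2\eta$ to above $y-\eta$. Label $i$ can make at most $1+n_i$ such moves. Hence $rN/32\le2n+\sum n_i\le rN/50+3rN/4000$, which is false.

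Now apply the claim again from time $s$, with $y-2\eta$ in place of $y$, and continue until the remaining time is less than $L^{-10}$. The remaining time is at least halved at each step, so the total loss is at most $2r^{1/3}/(1-2^{-1/3})\le10r^{1/3}$. The last stretch costs at most $1/L$.
\end{proof}

\begin{lem}\label{L:catch}
Let $1\le k\le L/2$. If at least $Ne^{-k}$ particles are initially at or above $y$, then w.o.p.\ $\gamma_t\ge y-Ck$ for all $t\in[4k,4k+1]$.
\end{lem}

\begin{proof}
The number of free descendants of a particle at time $s$ is geometric with mean $e^{s/2}$. By the many-to-one lemma, the expected number of them whose path has fallen $2s$ below its starting point is at most $1$. Take $s=4k$. By Chebyshev's inequality, w.o.p.\ more than $N$ free particles stay above $y-8k$ until time $4k$. They cannot all be in the system, so $\gamma$ reaches $y-8k$ by then. Repeated use of Lemma \ref{L:drop} gives the result.
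\end{proof}

Proposition \ref{P:min} is contained in the next statement.

\begin{prop}\label{P:rigid}
There is a constant $C_0$ such that for each $s\ge2a^2$, w.o.p.,
\[
|\gamma_{s+t}-\gamma_s|+|R_{s+t}-\gamma_s-L|\le C_0\ell\,(1+t/L^3)\qquad\text{for all }0\le t\le L^4.
\]
\end{prop}

\begin{proof}
Translate so that $R_0=L$, and put $T=L^3/500$. We show that w.o.p.
\begin{equation}\label{E:block}
R_t\le L+2\ell\ \text{ on }[0,T],\qquad\gamma_t\ge-C\ell\ \text{ on }[2a^2,T].
\end{equation}
Since $\gamma\le R-L$, the proposition follows by applying this from time $s-2a^2$ and then at intervals of length $T/2$.

Let $W=L+2\ell+1$ and $f(x)=e^{\mu x}\sin(\pi x/W)$. For $x\le W-1$ we have $f(x)\ge-1$ and $f(x)+2\ge ce^{\mu x}/L$. Until the first time $\sigma$ at which $R\ge L+2\ell$, the process $S=\sum_i(f(\xi_i)+2)$ has drift at most $\theta_WS+N$, by \eqref{E:ito}. Since $0<\theta_WT\le\ell/25$ and $S_0\le3N$, we get $\E S_{\sigma\wedge T}\le CNL^3e^{\ell/25}$. On the other hand $S_\sigma\ge cNe^{2\ell}/L$. This proves the first bound. We may now assume that $\gamma\le2\ell$ on $[0,T]$.

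We claim that w.o.p., at a time $t_0\le20\ell$, the system has $n$ particles at or above some level $x$, where
\begin{equation}\label{E:seed}
3\ell\le x\le L-41\ell,\qquad ne^x\ge Ne^{-33\ell}.
\end{equation}
As $\sum_{k\le N}1/k\le1+L$, there is a $k$ such that at least $k$ initial particles lie above $L-\log k-\ell$. Suppose first that $k\ge\sqrt N$. Since $\P(B_i(\ell)\ge4\ell)\ge e^{-13\ell}$, \eqref{E:right} gives the claim with $t_0=\ell$, $n\ge ke^{-14\ell}$ and $x=L-\log k+3\ell$. Suppose next that $k<\sqrt N$, and take $t_0=20\ell$. Each of the $k$ particles has more than $4e^{8\ell}$ free descendants at time $t_0$ with probability $1-O(e^{-2\ell})$. In total, the expected number of descendants which have fallen by $40\ell$ is at most $k$. By Markov's inequality, w.o.p.\ at least $ke^{8\ell}$ of them stay above $x=L-\log k-41\ell>2\ell$. These belong to the system, and \eqref{E:seed} holds.

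Translate these $n$ particles down to $x$, together with their free descendants, and apply Lemma \ref{L:strip} in the strip $(2\ell,L-40\ell)$, with $F=H$ and $x'=1$. Here $S\ge Ne^{-35\ell}$, and $\rho\ge e^{-\ell}$ for $t\le T$. Hence w.o.p., for each integer $t\in[a^2,T]$, at least $Ne^{-38\ell}$ free particles stay above $2\ell$ during $[t_0,t_0+t]$. They belong to the system, and Lemma \ref{L:catch} gives the second bound in \eqref{E:block}.
\end{proof}

\section{Local equilibrium}\label{S:local}

We now describe the system after a relaxation time much shorter than $L^3$. Put
\[
t_*=\ell^2L^2,\qquad h=L^2/\ell^4,\qquad J=[t_*,t_*+h].
\]
Suppose that the particles have colours in $\{1,\dots,q\}$, inherited by their children. Let $p^k_t$ be the proportion of particles of colour $k$. In terms of the heights $x_i$ at time $t$, define
\begin{gather*}
Z^k_t=2\pi^2\sum_{i\text{ of colour }k}e^{\mu(x_i-a)}\,\frac{\sin(\omega x_i)}{\omega},\qquad Y_t=\sum_ie^{\mu(x_i-a)},\\
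M_t=\frac1{NL^2}\sum_ie^{\mu x_i}\one\{L/20\le x_i\le3L/5\}.
\end{gather*}

\begin{prop}\label{P:local}
There is a universal $c_0>0$ with the following property. Fix $q$ and $\delta>0$, and colour the initial particles arbitrarily. For large $N$, with probability at least $1-L^{-1/5}$, for every colour $k$:
\begin{enumerate}[(i)]
\item for all $t\in J$, we have $|p^k_t-p^k_{t_*}|\le\delta$, $|Z^k_t-p^k_{t_*}|\le\delta$ and $Y_t\le L^{-2/3}$;
\item the fraction of $J$ during which $j_t$ has colour $k$ is within $\delta$ of $p^k_{t_*}$;
\item $M_{t_*}\ge c_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Translate so that $\gamma_{2a^2}=0$. Let $G_t$ be the event that $|\gamma|$ and $|R-L|$ are at most $2C_0\ell$ on $[2a^2,t]$. It holds w.o.p.\ for $t=L^3$. Consider the strips
\[
I_+=(-\ell^2,a+\ell^2),\qquad I_-=(\ell^2,a-\ell^2),
\]
and write $s_\pm$ and $\theta_\pm$ for the associated functions and rates. We have $0\le s_+-s_-\le C\ell^2/L$ and $\theta_\pm=O(\ell^2/L^3)$. On $G_t$, from any starting time after $2a^2$ and up to time $t$, the system contains the free process killed outside $I_-$ and is contained in the one killed outside $I_+$.

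\medskip\emph{Step 1: a time at which the mass is away from the edges.}
Let $\sigma$ be the first of the times $t_n=na^2$, $n\ge2$, at which $m_{t_n}(1)\le L^{1/2}m_{t_n}(s_+)$. On $\{\sigma>t_n\}\cap G_{t_n}$, \eqref{E:mean} and \eqref{E:kernel} give
\[
\E[m_{t_{n+1}}(1);G_{t_{n+1}}\mid\cF_{t_n}]\le Cm_{t_n}(s_+)\le CL^{-1/2}m_{t_n}(1).
\]
Hence $\E[m_{t_n}(1);G_{t_n},\sigma\ge t_n]\le(CL^{-1/2})^{n-2}Ne^{C\ell}$. But $m_{t_n}(1)\ge Ne^{-C\ell}$ on $G_{t_n}$. Taking $n=\lfloor\ell\rfloor$ shows that $\sigma\le\ell a^2$ w.o.p.

We condition on $\cF_\sigma$, assuming that $\sigma\le\ell a^2$ and that $G_\sigma$ holds. A superscript $k$ restricts $m$ to colour $k$. Put $z_k=m^k_\sigma(s_+)$ and $z=\sum_kz_k$. Then
\begin{equation}\label{E:z}
z=Ne^{O(\ell)},\qquad m_\sigma(1)\le L^{1/2}z,\qquad m_\sigma(s_+-s_-)\le C\ell^2L^{-1/2}z.
\end{equation}

\emph{Step 2: the profile on the scale $L$.}
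Let $m^{\pm,k}$ refer to the free process started from colour $k$ at time $\sigma$ and killed outside $I_\pm$. Let $\nu(f)=\frac2a\int_0^af(x)\sin(\omega x)dx$. For $s\in\{t_*-2h,t_*-h,t_*\}$, \eqref{E:mean}--\eqref{E:z} give
\[
\E\,m^{\pm,k}_s(f)=z_k\nu(f)+O(\ell^2L^{-1/2}z\|f\|_\infty),\qquad\Var m_s^{-,k}(f)\le e^{-\ell^2/2}z^2\|f\|_\infty^2.
\]
Apply Markov's inequality to $m_s^{+,k}(1)-m_s^{-,k}(1)\ge0$, and Chebyshev's inequality to $m_s^{-,k}(f)$. Outside an event of probability $O(\ell^2L^{-1/4})$, we obtain
\begin{equation}\label{E:profile}
|m^k_s(f)-z_k\nu(f)|\le CL^{-1/4}z\|f\|_\infty,
\end{equation}
simultaneously for these three times and for any $L^C$ functions $f$ chosen at time $\sigma$.

Consider the martingales $V^\pm_t=e^{-\theta_\pm(t-\sigma)}m_t^{\pm,k}(s_\pm)$, up to time $t_*+h$. By \eqref{E:var} and Doob's inequality, w.o.p.\ $V^-$ stays within $z/L$ of its initial value. The martingale $V^+-(1-L^{-1/2})V^-$ is nonnegative, and its initial value is $O(\ell^2L^{-1/2}z)$. Also $e^{-\omega^2t/2}m_t(1)$ is a supermartingale, and $m_{t_*}(1)\le2z$ when \eqref{E:profile} holds. By the maximal inequality, outside a further event of probability $O(\ell^2L^{-1/4})$,
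\begin{equation}\label{E:unif}
|m^k_t(s_+)-z_k|\le CL^{-1/4}z,\qquad m_t(1)\le L^{1/4}z\qquad\text{for all }t\in J.
\end{equation}

\emph{Step 3: test functions near the left edge.}
Define $b=O(\ell)$ by $Ne^{\mu b}=2\pi z/a^2$. Fix a smooth function $g\ge0$ with compact support in $(0,\infty)$. Let $\tilde g_r$ be the image of $e^{-\mu u}g(u)$ under the Dirichlet heat semigroup of $(0,\infty)$ at time $r$. Put
\[
g_r(u)=e^{\mu u+\omega^2r/2}\,\tilde g_r(u),\qquad\bar g_r(u)=\int_0^ug_r,
\]
both being zero for $u\le0$. Then $\partial_rg_r=\cA g_r$ on $(0,\infty)$, and $\int u\tilde g_r(u)du$ does not depend on $r$. For $r\in[h/2,3h]$, we have $0\le\tilde g_r(u)\le Cuh^{-3/2}e^{-u^2/(Ch)}$.

Let $b'-b$ be a fixed constant, let $s\in\{t_*-2h,t_*-h\}$, and let $\phi$ be $g_r$ or $\bar g_r$, where $r\in[h/2,3h]$ and $s+r$ lies on the grid $t_*+h+L^{-1}\mathbb Z$. We claim that \eqref{E:profile} implies
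\begin{equation}\label{E:test}
\frac1N\sum_{i\text{ of colour }k}\phi(\xi_i(s)-b')=\frac{z_k}z\,e^{b-b'}\int_0^\infty ue^{-u}g(u)\,du+o(1).
\end{equation}
Indeed, take $f(x)=e^{-\mu x}\phi(x-b')$. Up to the factor $e^{-\mu b'+\omega^2r/2}$, the function $f(b'+\cdot)$ is either $\tilde g_r$ or its convolution with $e^{-\mu u}\one_{u>0}$. In both cases $z\|f\|_\infty\le CNL^2/h$, so the error in \eqref{E:profile} is $o(N)$. Since $\ell\ll\sqrt h\ll L$, we can replace $\sin(\omega x)$ by $\omega(x-b')$ in $\nu(f)$. This gives \eqref{E:test}.

We also need to bound fluctuations. Let $\vartheta=h^{-1/2}=\ell^2/L$. Comparison with the heat semigroup of the whole line shows that $g_r+|g_r'|+\bar g_r\le Ce^{(\mu-\vartheta)u}$ for $r\le3h$ and $u>0$. As long as $G_t$ holds,
\begin{equation}\label{E:bracket}
h\sum_ie^{2(\mu-\vartheta)(\xi_i(t)-b')}\le he^{2(\mu-\vartheta)(R_t-b')}\le N^2e^{-\ell^2}.
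\end{equation}
The two martingales used below therefore have brackets at most $CN^2e^{-\ell^2}$, once suitably stopped. So w.o.p.\ their increments are $o(N)$.

\medskip\emph{Step 4: an upper bound on $\gamma$.}
Fix a small $\e>0$, and let $g$ be a probability density supported in $(0,\e)$. Let $t\in[t_*-h,t_*+h]$ be a grid point. Apply \eqref{E:ito} to $\phi(s,x)=\bar g_{t-s}(x-b)$ on $[t_*-2h,t]$. This function is nonnegative and increasing in $x$, so that $N\phi(s,\gamma_s)^2\le\sum_i\phi(s,\xi_i)^2$ and \eqref{E:bracket} controls the bracket. Integrating the equation for $g_r$ gives
\[
(\partial_s+\cA)\phi(s,x)=\tfrac12g_{t-s}'(0+)\one\{x>b\}.
\]
Since $\frac12\tilde g_r'(0+)$ is the rate at which $\tilde g_r$ loses mass, $\int_0^{3h}\frac12g_r'(0+)dr\le\int e^{-u}g(u)du+o(1)$. With \eqref{E:test} we get
\[
\frac1N\sum_i\bar g_0(\xi_i(t)-b)\le\int_0^\infty(1+u)e^{-u}g(u)\,du+o(1)<1.
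\]
The left side would equal $1$ if $\gamma_t\ge b+\e$. So $\gamma_t<b+\e$ at all grid points. By Lemma \ref{L:drop}, $\gamma\le b+2\e$ throughout $[t_*-h,t_*+h]$.

\medskip\emph{Step 5: conclusion.}
Now take $g\le1$ with $\int ue^{-u}g(u)du\ge1-\e$, and $b'=b+3\e$. Start the free process from colour $k$ at time $t_*-h$, and kill it at $b'$. For a grid point $t\in[t_*-1,t_*+h]$, the sum of $g_{t-s}(\xi(s)-b')$ over this process is a martingale in $s$. We stop it when $G_s$ fails or $\gamma_s>b+2\e$. Until then the killed process is contained in the system, so \eqref{E:bracket} applies. By \eqref{E:test}, at time $t$ the system has at least $N(z_k/z-5\e)$ particles of colour $k$ above $b'$.

Summing over colours, $|p^k_t-z_k/z|\le5q\e$, and at most $5q\e N$ particles are below $b$. W.o.p.\ only $o(N)$ clocks ring between consecutive grid points. Using Lemma \ref{L:drop} with $r=500q\e+O(1/L)$, we conclude that for all $t\in J$,
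\[
|p^k_t-z_k/z|\le6q\e,\qquad|\gamma_t-b|\le C\e^{1/3},
\]
where $C$ depends only on $q$. On $I_+$ we have $\sin(\omega(x-\gamma_t))=s_+(x)+O(\ell^2/L)$. So \eqref{E:unif} and the definition of $b$ give $Z^k_t=e^{\mu(b-\gamma_t)}(z_k/z+o(1))$ and $Y_t\le CL^{-3/4}$. Taking $\e$ small proves (i).

For (ii), use \eqref{E:ito} with $\phi=1$. The number of particles of colour $k$ has drift $\frac N2(p^k_t-\one\{j_t\text{ has colour }k\})$. Over $J$ it changes by at most $N=o(Nh)$, and its bracket is $O(Nh)$. Part (iii) follows from \eqref{E:profile} with $f=\one_{[L/10,L/2]}$.
\end{proof}

The next lemma will control what happens on the exceptional event in Proposition \ref{P:local}.

\begin{lem}\label{L:flux}
W.o.p., $\int_JM_t^{-1}dt\le C\ell L^2$.
\end{lem}

\begin{proof}
Use the same translation and events $G_t$ as above. Let $\chi$ be the convolution of $-\cos(4\pi u)\one\{u\le3/8\}$ with a smooth even probability density supported in $[-1/100,1/100]$. The kink at $3/8$ is convex, so $\chi''\ge-16\pi^2\chi$. Moreover $|\chi|\le1$, $\chi\le-1/2$ near $0$, $\chi\le0$ on $[-1/10,1/10]$, and $\chi=0$ on $[1/2,\infty)$.

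Let $Q_t=m_t(\chi(\cdot/L))$. On $G_t$ we have $Q_t\le NL^2e^{\mu\gamma_t}M_t$. By \eqref{E:ito}, the drift of $Q$ is at least $-\theta Q_t+\frac N4e^{\mu\gamma_t}$, where $\theta=8\pi^2/L^2-\omega^2/2$ is of order $L^{-2}$. Only particles below $L/2$ contribute, so the bracket over $[2a^2,t_*+h]$ is at most $N^{3/2}e^{C\ell}$. Thus w.o.p.\ the martingale part of $Q$ on this interval is at most $N^{4/5}$ in absolute value. Subtracting it, we get an absolutely continuous process $\tilde Q$ with
\[
\tilde Q_t'\ge-\theta\tilde Q_t+\tfrac N8e^{\mu\gamma_t},\qquad|\tilde Q_t|\le Ne^{C\ell},\qquad e^{\mu\gamma_t}\ge e^{-C\ell}.
\]
Since $\theta t_*\ge c\ell^2$, it follows that $\tilde Q\ge Ne^{-C\ell}$ on $J$, and so $\tilde Q\le2Q$ there. Therefore
\[
\int_J\frac{dt}{L^2M_t}\le2\int_J\frac{Ne^{\mu\gamma_t}}{\tilde Q_t}\,dt\le16\left(\theta h+\log\frac{\tilde Q_{t_*+h}}{\tilde Q_{t_*}}\right)\le C\ell.\qedhere
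\]
\end{proof}

\section{Proof of Theorems \ref{T:BS} and \ref{T:speed}}

\subsection{An oscillating wave}

\begin{lem}\label{L:wave}
For large $N$ there is a solution $w:\R\to(-1,1)$ of $\cA w=w^2/2$ such that
\begin{equation}\label{E:wave}
w(x)=\kappa_N\,e^{\mu(x-a)}\frac{\sin(\omega x)}\omega+O(e^{3(x-a)/2}),\qquad x\le a,
\end{equation}
where $\kappa_N\to\kappa\in(0,\infty)$. Its last zero $x_*$ lies in $(-1,1)$, it is increasing on $[x_*,\infty)$, and $1-w(x)\le Ce^{-c(x-a)}$.
\end{lem}

\begin{proof}
The equation is $w''-2\mu w'+w-w^2=0$. For $\mu=1$ it has the critical wave $w_0$ of \cite{KPP}, which increases from $0$ to $1$. We normalise it by $w_0(0)=1/2$. In the phase plane, $w_0$ is a branch of the stable manifold of the saddle $(1,0)$. For $\mu$ close to $1$, let $w$ be the corresponding branch, normalised in the same way. Stable manifolds depend continuously on parameters, and the origin is a source with eigenvalues $\mu\pm i\omega$ close to $1$. Hence $w\to w_0$ uniformly, and $1-w(x)\le Ce^{-cx}$ and $|w(x)|\le Ce^{3x/4}$, uniformly in $N$.

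The function $v=e^{-\mu x}w$ solves $v''+\omega^2v=e^{-\mu x}w^2$, and $v,v'$ decay exponentially at $+\infty$. So
\[
v(x)=\int_x^\infty\frac{\sin(\omega(y-x))}\omega\,e^{-\mu y}w(y)^2dy.
\]
For $x$ bounded above, extending the integral to $\R$ makes an error $O(e^{x/2})$. Write $\int_\R e^{(i\omega-\mu)y}w(y)^2dy=A_Ne^{i\omega y_N}$, with $A_N>0$ and $|\omega y_N|\le\pi$. By dominated convergence, $A_N$ has a positive limit and $y_N$ has a finite limit. We obtain $w(x)=A_Ne^{\mu x}\sin(\omega(y_N-x))/\omega+O(e^{3x/2})$. Translating $y_N$ to $a$ gives \eqref{E:wave}.

By \eqref{E:wave}, $w(-1)<0$, and $w>0$ on $[1,a-C]$ for some $C$. Convergence to $w_0$ shows that $w>0$ on $[a-C,\infty)$. Finally, every critical point at which $0<w<1$ is a strict local maximum. Since $w$ increases near $+\infty$, there is none in $(x_*,\infty)$.
\end{proof}

In particular,
\begin{equation}\label{E:wbounds}
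|w(x)|\le C(1+|x|)e^{\mu(x-a)}\ \text{ on }\R,\qquad w(x)\ge cxe^{\mu(x-a)}\ \text{ on }[1,9a/10].
\end{equation}

Fix $\alpha\in\R^q$ and put $\beta_k=e^{\alpha_k}$. Let $k(i)$ be the colour of $i$, and let $w_i=w(\xi_i(t)+\alpha_{k(i)}-y)$. Define
\[
U^\alpha_t(y)=\prod_i(1-w_i),\qquad\Phi^\alpha_t=\int_\R\big(\one\{y>0\}-U^\alpha_t(y)\big)dy.
\]
Write $j=j_t$. By the equation for $w$, the motion of the particles gives $U$ the drift $\frac12U\sum_iw_i$. A ring of clock $i$ multiplies $U$ by $(1-w_i)/(1-w_j)$. Adding these contributions, the drift of $U^\alpha_t(y)$ is exactly
\begin{equation}\label{E:drift}
\Gamma^\alpha_t(y)=\frac12\,w_j\Big(N-\sum_iw_i\Big)\prod_{i\ne j}(1-w_i).
\end{equation}

Let $\bar w=w\one_{[x_*,\infty)}$, which is nondecreasing. By \eqref{E:wbounds}, replacing $w$ by $\bar w$ multiplies any subproduct of $U$ by $1+O(L^{-3})$, and changes $\Phi$ by $O(L^{-3})$. By monotonicity it follows that
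\begin{equation}\label{E:bounded}
|\Phi^\alpha_t-\Phi^0_t|\le\|\alpha\|_\infty+O(L^{-3}).
\end{equation}
For the same reason $\gamma_t-C_N\le\Phi^0_t\le\max_i\xi_i(t)+C_N$, with $C_N$ depending only on $N$. Put
\[
P_t(u)=\prod_{i\ne j}(1-\bar w(x_i+u)),\qquad\Theta_t=\int_\R(1+|u|)e^{\mu u}P_t(u)\,du.
\]
These quantities do not depend on the colours. By \eqref{E:wbounds},
\begin{equation}\label{E:dom}
|\Gamma^\alpha_t(\gamma_t-u)|\le CL^{-3}(1+|u|)e^{\mu u}P_t(u-\|\alpha\|_\infty),\qquad\int|\Gamma^\alpha_t(y)|dy\le CL^{-3}\Theta_t,
\end{equation}
and also
\begin{equation}\label{E:P}
P_t(u)\le\exp\big(-c(M_t+L^{-3})e^{\mu u}\big),\qquad1\le u\le L/4.
\end{equation}
For $u\ge L/4$ we use $P_t(u)\le(1-w(u))^{N-1}$. This is at most $\exp(-N^{1/5})$, and at most $e^{-cNu}$ for $u\ge2a$. So this range contributes $o(1)$ to $\Theta_t$, and for every configuration
\begin{equation}\label{E:Theta}
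\Theta_t\le C+\frac{C\log L}{M_t+L^{-3}}.
\end{equation}
In particular Fubini's theorem applies, and $\Phi^\alpha_t+\int_0^t\int\Gamma^\alpha_s(y)\,dy\,ds$ is a martingale.

Call a configuration \emph{regular} if $Y\le L^{-2/3}$ and $\frac12\le\sum_kZ^k\le2$. Let $\kappa'=\kappa/(2\pi^2)$, and let $\gamma_E$ be Euler's constant.

\begin{lem}\label{L:regular}
Uniformly over regular configurations and their colourings, $\Theta\le C$. Moreover, with $\Lambda=\sum_k\beta_kZ^k$ and $r=\beta_{k(j)}/\Lambda$,
\begin{align}
U^\alpha(\gamma-u)&=\exp(-\kappa'\Lambda e^u)+o(1)\quad\text{uniformly in }u,\label{E:U}\\
\Phi^\alpha&=\gamma+\log(\kappa'\Lambda)+\gamma_E+o(1),\label{E:Phi}\\
\int\Gamma^\alpha(y)\,dy&=\pi^2L^{-3}\big(r(\log r-\log\kappa'-\gamma_E)+o(1)\big).\label{E:Gamma}
\end{align}
\end{lem}

\begin{proof}
All heights are at most $a-\frac23\log L$. For $|u|\le\frac12\log L$, \eqref{E:wave} therefore gives
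\[
\sum_{i\text{ of colour }k}w(x_i+u)=e^{\mu u}\big(\kappa'Z^k+o(1)\big),\qquad\sum_iw(x_i+u)^2\le Ce^{\mu u}Y=o(1).
\]
This proves \eqref{E:U} on compact sets. It also gives $P(u)\le\exp(-ce^{\mu u})$ for $1\le u\le\frac12\log L$. We use monotonicity on $[\frac12\log L,4\log L]$, and \eqref{E:P} beyond, to get $P(u)\le\exp(-ce^{u/8})$ for $1\le u\le L/4$. For $u\le0$, \eqref{E:wave} gives $|1-U^\alpha(\gamma-u)|\le C(1+|u|)e^{\mu u}$. These bounds and \eqref{E:dom} show that $\Theta\le C$, extend \eqref{E:U} to all $u$, and allow us to pass to the limit under the integrals.

Now \eqref{E:Phi} is the formula for the mean of a Gumbel law. By \eqref{E:wave} and \eqref{E:drift}, with $\alpha'=\alpha_{k(j)}$,
\[
L^3\int\Gamma^\alpha(y)\,dy=\frac\kappa2\int_\R(u+\alpha')e^{u+\alpha'}\exp(-\kappa'\Lambda e^u)\,du+o(1).
\]
The substitution $v=\kappa'\Lambda e^u$ gives \eqref{E:Gamma}, since $\kappa/(2\kappa')=\pi^2$.
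\end{proof}

For a probability vector $p$, let $\beta\cdot p=\sum_k\beta_kp^k$ and
\[
\mathcal H_\beta(p)=\sum_kp^k\,\frac{\beta_k}{\beta\cdot p}\log\frac{\beta_k}{\beta\cdot p}.
\]

\begin{lem}\label{L:window}
We have $\E\int_J\Theta_t\,dt\le Ch$. If the colours are assigned at time $0$, then
\[
\E\left|\int_J\left(\frac{L^3}{\pi^2}\int\Gamma^\alpha_t(y)\,dy-\mathcal H_\beta(p_t)+\log\kappa'+\gamma_E\right)dt\right|=o(h).
\]
\end{lem}

\begin{proof}
Let $G$ be the event of Proposition \ref{P:local}, with $\delta$ small. On $G$, the configuration is regular throughout $J$. By \eqref{E:Gamma} and parts (i) and (ii) of that proposition, the integral in the statement is then at most $(C\delta+o(1))h$ in absolute value. By \eqref{E:Theta} and Lemma \ref{L:flux},
\[
\E\Big[\int_J\Theta_t\,dt;\,G^c\Big]\le CL^{-1/5}\ell^2L^2+o(1)=o(h).
\]
Both claims follow, using \eqref{E:dom} and the fact that $\delta$ is arbitrary.
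\end{proof}

By the Markov property, Proposition \ref{P:local} and Lemma \ref{L:window} hold on every interval $[s,s+h]$ with $s\ge t_*$, provided that the colours are assigned by time $s-t_*$.

\begin{proof}[Proof of Theorem \ref{T:speed}]
Take $q=1$ and $\alpha=0$, and sum Lemma \ref{L:window} over consecutive intervals. This shows that all limit points of $\E\Phi^0_t/t$, as $t\to\infty$, are equal to $\pi^2L^{-3}(\log\kappa'+\gamma_E+o(1))$. On the other hand, $\Phi^0_t/t\to v_N/\sqrt2-\mu$ almost surely. The convergence also holds in $L^1$, by comparison with the extreme particles of the free process. Finally $\mu=1-\pi^2/(2L^2)+3\pi^2L^{-3}\log L+o(L^{-3})$, and the theorem follows with $c_*=\sqrt2\pi^2(\log\kappa'+\gamma_E)$.
\end{proof}

\subsection{Identification of the coalescent}

For a smooth function $f$ on the simplex with vertices $e_k$, let
\[
\cG f(p)=\int_0^1\sum_kp^k\big(f((1-x)p+xe_k)-f(p)\big)\frac{dx}{x^2}.
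\]
We recall the duality of Bertoin and Le Gall \cite{BLG}. Let $f(p)=p^{k_1}\cdots p^{k_n}$. Expanding the product shows that $\cG$ acts on $f$ by merging sets of factors at the Bolthausen--Sznitman rates. Hence $\cG$ preserves polynomials of degree at most $n$. Furthermore, $e^{\tau\cG}f(p)$ is the probability that $1,\dots,n$ receive the colours $k_1,\dots,k_n$ when the blocks of the coalescent at time $\tau$ are coloured independently with law $p$. From the identity $\int_0^1[\log(1+x(r-1))-x(r-1)]x^{-2}dx=r-1-r\log r$, we also obtain
\begin{equation}\label{E:Glog}
\cG f_\beta=-\mathcal H_\beta,\qquad\text{where }f_\beta(p)=\log(\beta\cdot p).
\end{equation}

\begin{prop}\label{P:forward}
Let $s\ge t_*$, and suppose that colours have been assigned by time $s-t_*$. At time $s$, give each particle an independent uniform mark in $\{1,\dots,q'\}$, and take the pair (colour, mark) as its new colour. Let $p(\tau)$ be the vector of proportions of the new colours at time $s+\tau L^3/\pi^2$. Let $\bar p$ be the product of $p_s$ and the uniform law on marks. Then for each $\tau>0$ and each polynomial $f$,
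\[
\E f(p(\tau))-\E\big[e^{\tau\cG}f(\bar p)\big]\to0.
\]
\end{prop}

\begin{proof}
We work with the new colours. At time $s$, the configuration is regular with probability tending to $1$. Given $\cF_s$, the $Z$-weight of a new colour is then a sum of independent terms with total variance $O(Y_s)=o(1)$. So by Proposition \ref{P:local}, the vector of these weights is $\bar p+o(1)$ in probability. By \eqref{E:bounded} and \eqref{E:Phi},
\[
\E[\Phi^\alpha_s-\Phi^0_s]=\E f_\beta(\bar p)+o(1).
\]
At time $s+\tau L^3/\pi^2$, the same expectation is $\E f_\beta(p(\tau))+o(1)$, again by Proposition \ref{P:local}.

The difference between the two is the expected drift. By \eqref{E:dom} and the first part of Lemma \ref{L:window}, the interval $[s,s+t_*]$ contributes $O(t_*/L^3)$. We cut the remaining time into intervals of length $h$, and apply the second part of the lemma to $\alpha$ and to $0$. In view of \eqref{E:Glog}, we find that
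\begin{equation}\label{E:mp}
\E f(p(\tau))-\E f(\bar p)-\int_0^\tau\E\,\cG f(p(u))\,du\to0
\end{equation}
for $f=f_\beta$ and every positive vector $\beta$.

As a function of $\beta$, the left side is holomorphic and bounded, uniformly in $N$, on a complex neighbourhood of $(1,\dots,1)$. By Montel's theorem and the identity theorem, all its derivatives at this point tend to $0$. The derivatives of $f_\beta(p)$ at this point are nonzero multiples of all the nonconstant monomials in $p$. So \eqref{E:mp} holds for every polynomial $f$. For each $n$, this is a linear integral equation for the moments of order at most $n$, with an error which is bounded and tends to $0$ pointwise in $\tau$. Gronwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BS}]
Fix $0<\tau_1<\dots<\tau_m<\tau_*$, and let $t$ be the sampling time in the new units. At each time $t-\tau_iL^3/\pi^2$, give all particles independent uniform marks in $\{1,\dots,q'\}$. A sampled particle inherits one mark from each of these times. Up to $O(1/N)$, the probability that the sample has a prescribed array of marks is the expectation of a monomial in the proportions at time $t$.

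Apply Proposition \ref{P:forward} $m$ times, going backwards in time. By duality and the Markov property of the coalescent, the array converges in law to the one obtained by marking the blocks of the coalescent independently at each time $\tau_i$. Both in the particle system and in the coalescent, the partitions given by equality of marks are the ancestral partitions, except with probability at most $mn^2/q'$. Let $q'\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{T:MRCA}}

\subsection{The upper bound}

Theorem \ref{T:BS} shows that one family soon makes up most of the population. To see how fast the others disappear, we first improve the lower bound on $\gamma$ from $O(\ell)$ to $O(1)$.

\begin{lem}\label{L:floor}
If $M_0\ge c_0$, then w.o.p.\ $\gamma_t\ge\gamma_0-C$ for all $t\in[2a^2,L^3/\ell]$.
\end{lem}

\begin{proof}
Let $\gamma_0=0$. Choose a set of initial particles in $[L/20,3L/5]$ for which $\sum e^{\mu\xi_i}$ lies in $[c_1NL^2,2c_1NL^2]$, where $c_1\le c_0/2$ is a small constant. Let $n_t$ be the size of a branching Brownian motion started from this set and killed outside $I=(0,L-\ell)$. By \eqref{E:mean} and \eqref{E:kernel}, $cc_1N\le\E n_t\le Cc_1N$ for $a^2\le t\le L^3/\ell$. The upper bound also holds for $t\le a^2$, because $p^I_t(x,y)\le Cy/L^2$ when $x\in[L/20,3L/5]$ and $y\le L/40$. By \eqref{E:var}, $\Var n_t\le L^CN^2e^{-\ell}$. So if $c_1$ is small, then w.o.p.\ $n_t\le N/4$ at all integer times up to $L^3/\ell$, and $n_t\ge cN$ at those after $a^2$. Comparison with a Yule process gives $n_t<N$ in between.

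While $n_t<N$, we can couple this process with the system so that its particles are matched to distinct labels lying to their right. This is a version of a coupling in \cite{Maillard}. Each particle uses the Brownian motion and the clock of its label. When it branches, its child is matched to the child born in the system. If the deleted particle of the system had a partner, that partner is given an unmatched label. Such a label exists, and lies to the right of the deleted particle. All other events only move labels to the right.

Thus w.o.p.\ the system has $cN$ particles above $0$ at each integer time in $[a^2,L^3/\ell]$. Now apply Lemma \ref{L:catch}.
\end{proof}

\begin{lem}\label{L:tight}
For each $\e>0$ there is $K$ such that, for large $N$,
\[
\P\Big(\inf_{L^3\le t\le2L^3}\gamma_t\ge\gamma_{L^3}-K\Big)\ge1-\e.
\]
\end{lem}

\begin{proof}
Let $s_n=L^3+(n-1)L^3/(2\ell)$, for $0\le n\le\lceil2\ell\rceil$. With probability $1-o(1)$, the configurations at all these times are regular and satisfy $M\ge c_0$. By Lemma \ref{L:floor}, it suffices to show that $\max_n|\gamma_{s_n}-\gamma_{s_0}|$ is tight. Consider
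\[
\Psi_t=\frac1K\int_K^{2K}\big(U^0_t(\gamma_{s_0}-y)+1-U^0_t(\gamma_{s_0}+y)\big)dy,\qquad t\ge s_0.
\]
This process is bounded, and is at least $-O(L^{-3})$. By \eqref{E:U}, $\E\Psi_{s_0}\le Ce^{-K}+o(1)$. By \eqref{E:dom} and Lemma \ref{L:window}, the total variation of its drift up to time $3L^3$ has expectation at most $C/K$. By optional stopping, $\Psi$ reaches $1/2$ by that time with probability at most $C/K+o(1)$. But for large $K$, \eqref{E:U} shows that $\Psi_t\ge1/2$ whenever the configuration is regular and $|\gamma_t-\gamma_{s_0}|\ge3K$.
\end{proof}

We measure the size of a family $B$ by
\[
S^B_t=\sum_{i\in B}\psi(x_i),\qquad\psi(x)=\big(1+\min(x,(a-x)_+)\big)e^{x-a}.
\]
The function $\psi$ is increasing on $[0,\infty)$, so $B$ is extinct as soon as $S^B<e^{-a}$.

\begin{lem}\label{L:decline}
There is a universal $C$ such that for $K\ge1$, $1\le D'\le a/2$ and $t\le L^3$,
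\[
\P\Big(\inf_{[0,t]}\gamma\ge\gamma_0-K,\ \ S^B_t>CD'e^{-D'(1+\pi^2t/a^3)}\Big)\le CKe^{K+D'}S^B_0.
\]
\end{lem}

\begin{proof}
Let $\gamma_0=0$. We may assume that $S_0^B\le e^{-K-D'-3}$. Put $W=a-D'$, $\mu'=\sqrt{1-\pi^2/W^2}$ and $v=\mu-\mu'$. Then $\pi^2D'/a^3\le v\le CD'/a^3$. In the coordinate $u=\xi(s)+K+1+vs$, particles have drift $-\mu'$, and those of $B$ start in $[1,W-2]$. Let
\[
\phi(u)=W\sin(\pi u/W)e^{\mu'(u-W)},
\]
which is comparable to $\min(u,W-u)e^{u-W}$ on $[0,W]$.

By \eqref{E:ito}, $\sum_B\phi(u_i)$ is a nonnegative supermartingale until either $\gamma<-K$ or a particle of $B$ reaches $u=W-1$. Its initial value is at most $CKe^{K+D'}S_0^B$. Since $\phi(W-1)\ge c$, the maximal inequality shows the following. Except with the stated probability, on the event $\inf_{[0,t]}\gamma\ge-K$, no particle of $B$ reaches $W-1$ and the sum at time $t$ is at most $c$. In that case $x_i\le u_i-vt$ at time $t$, and so $\psi(x_i)\le\psi(u_i-vt)\le CD'e^{-D'-vt}\phi(u_i)$. Summing over $B$ proves the lemma.
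\end{proof}

We now show that, for each $\e>0$, with probability tending to $1$ the population at time $(1+C\e)L^3\log L/\pi^2$ descends from a single initial particle. By the Markov property, this is the upper bound in Theorem \ref{T:MRCA}.

Take $K$ from Lemma \ref{L:tight}, with error $10^{-4}$. Call a configuration \emph{safe} if, starting from it, $\inf_{[0,L^3]}\gamma\ge\gamma_0-K$ with probability at least $0.99$. From any configuration, the system is safe at time $L^3$ with probability at least $0.99$. Lemma \ref{L:decline}, with $D'=D/2$ and $t=L^3$, gives a constant $D_0\ge2$ with the following property.
\begin{quote}
$(*)$ Suppose that the system is safe and that $S^B\le e^{-D}$, where $D_0\le D\le a$. Then with probability at least $0.97$, after a time $L^3$ it is safe and $S^B\le e^{-2D}$.
\end{quote}

Next we claim that there is an integer $n_0$ such that, from any configuration, the following holds at time $n_0L^3$ with probability at least $1/2$. The system is safe, and for some initial particle, the set $B$ of particles not descending from it has $S^B\le e^{-D_0}$.

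To see this, fix a small $\delta>0$. For the family $F$ of an initial particle, write $p^F$ and $Z^F$ for its proportion and its $Z$-weight at time $n_0L^3$. By Theorem \ref{T:BS} for a sample of size two, $\E\sum_F(p^F)^2\ge1-\delta^2$ if $n_0$ is large. So some $F$ has $p^F\ge1-\delta$, with probability at least $1-\delta$. Now colour the initial particles red or blue by independent fair coins. By Proposition \ref{P:local}, $\sum_{F\text{ red}}(Z^F-p^F)\to0$ in probability. Changing the coin of $F$ changes this sum by $|Z^F-p^F|$, so $\max_F|Z^F-p^F|\to0$ in probability. Also $\sum_FZ^F\to1$ and $Y\to0$ in probability. The complement $B$ of the largest family thus satisfies $S^B\le C(Z^B+Y)\le C\delta$ with probability $1-\delta-o(1)$. This proves the claim.

A \emph{trial} consists of this step followed by $n_1=\lceil\log_2\ell^2\rceil$ applications of $(*)$. It lasts a time $O(L^3\log\log L)$. Whatever the past, it ends with $S^B\le e^{-\ell^2}$ with probability at least $\frac12(0.97)^{n_1}\ge(\log L)^{-1/2}$. Hence, with probability tending to $1$, some trial succeeds before time $L^3(\log L)^{2/3}$.

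After the first success, we use Lemma \ref{L:decline} with $K=2C_0\ell$. By Proposition \ref{P:rigid}, the condition on $\gamma$ then holds w.o.p. Suppose that $S^B\le e^{-D}$, where $D\ge\ell^2$, and put $D'=D-K-2\ell$. If $D'\le a/2$, then after a time $\e L^3$ we can w.o.p.\ replace $D$ by $(1+\pi^2\e-\e^2)D$. So $D'$ exceeds $a/2$ within a time $(1+C\e)L^3\log L/\pi^2$. One more application, with $D'=a/2$ and $t=L^3$, gives $S^B<e^{-a}$. Then $B$ is extinct, as required.

\subsection{The lower bound}

A \emph{cluster} is a set of particles whose heights lie in $[\ell^2,\ell^3]$.

\begin{lem}\label{L:cluster}
Let $s\ge3a^2$.
\begin{enumerate}[(i)]
\item W.o.p.\ there is a cluster of at least $3Ne^{-\ell^3}$ particles at time $s$.
\item Let $2\ell^3\le W\le a$, and let $t,F,\rho$ be as in Lemma \ref{L:strip}. Given $\cF_s$, choose a cluster of $n$ particles with $n\rho^2\ge e^W$. Then w.o.p.\ at time $s+t$ it has a cluster of at least $n\rho e^{-\ell^2}$ descendants whose transverse displacements lie in $F$.
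\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\P(B_i(\ell^2)\ge2\ell^2)\ge e^{-5\ell^2}$. By \eqref{E:right} and Proposition \ref{P:rigid}, both applied from time $s-\ell^2$, w.o.p.\ at least $Ne^{-6\ell^2}$ particles have height at least $\ell^2$ at time $s$. The bound on $R_s$ shows that at most $Ne^{C\ell-\ell^3}$ have height above $\ell^3$.

(ii) Apply Lemma \ref{L:strip} to the strip of width $W$ whose left end is $\gamma_s+\ell^2/2$, with $x'=\ell^2$. Here $S\ge ne^{\ell^2/2}$. By Proposition \ref{P:rigid}, the particles counted belong to the system, and their final heights are $\frac32\ell^2+O(\ell)$.
\end{proof}

Fix a small $\e>0$, and consider a cluster of at least $Ne^{-D}$ particles, where $\ell^3\le D\le\e L$. Take $W=L-(1+30\e)D$, $t=\e L^3$ and $F=H$. Then $\rho\ge\exp(-(\pi^2\e+C\e^2)D)$. Since $2\pi^2<30$, Lemma \ref{L:cluster}(ii) applies. It gives a cluster of descendants with $D$ replaced by $(1+\pi^2\e+C\e^2)D$. Starting from $D=\ell^3$ and iterating, we see that w.o.p.\ the cluster has descendants for a time at least $(1-C\e)L^3\log L/\pi^2$.

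Let $s$ precede the observation time by this amount. By Lemma \ref{L:cluster}(i), there are two disjoint clusters of at least $Ne^{-\ell^3}$ particles at time $s$. Both have descendants at the observation time. This proves the lower bound, and hence Theorem \ref{T:MRCA}. \qed

\section{Proof of Theorem \ref{T:shape}}\label{S:shape}

Let $T=L^3\log L$. We shift time so that the system is observed at time $T$. By assumption, it has already run for a time at least $T$ before time $0$. Translate so that $\gamma_0=0$. By Proposition \ref{P:rigid}, w.o.p.
\begin{equation}\label{E:long}
|\gamma_t|+|R_t-L|\le\ell^2\qquad\text{for all }t\in[0,T].
\end{equation}
For a particle alive at time $t$, we use the coordinates
\[
\tau=\pi^2t/L^3,\qquad x=\xi(t)/L,\qquad z=\pi(\zeta(t)-\zeta(0))/L^2,
\]
where $\zeta(0)$ is the transverse position of its ancestor at time $0$. By the upper bound in Theorem \ref{T:MRCA}, with probability tending to $1$ all particles alive after time $T/2$ have the same such ancestor. We first prove the theorem for the points $(x,z)$.

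\subsection{The outer bound}

Let $\eta=1/\ell$ and $\e=\ell^{-3}$. Define $v=(|z|-\eta(1+\tau))_+$ and
\[
\varpi(\tau,z)=\sqrt{(1+5\e)^2-(1-\eta)v^2},\qquad\phi=e^{\mu\xi-L\varpi}\sin\frac{\pi(x+2\e)}\varpi,
\]
on the domain $\mathcal D=\{-\e\le x\le\varpi-3\e\}$. For $t\le T$ we have $\eta(1+\tau)=o(1)$. Thus $\mathcal D$ is within $o(1)$ of $\cE$, and $\varpi=\sqrt{(1-|z|^2)_+}+o(1)$ on $\mathcal D$. Moreover, on $\mathcal D$ we have $\varpi\ge2\e$, the sine is at least $c\e$, and $\varpi$ is $C^1$ with first and second derivatives bounded by $\ell^C$. Differentiating, we find
\begin{align*}
\frac{(\partial_t+\cA+\frac12\Delta_\zeta)\phi}{\phi}
&=\frac{\pi^2}{L^2}\left(-\partial_\tau\varpi+\frac12|\nabla_z\varpi|^2+\frac12-\frac1{2\varpi^2}\right)+O(\ell^CL^{-3})\\
&=\frac{\pi^2}{2L^2\varpi^2}\Big(10\e+25\e^2-\eta(1-\eta)v(2\varpi+v)\Big)+O(\ell^CL^{-3}).
\end{align*}
Where $\varpi\le1+4\e$, we have $v\ge\sqrt\e$ and $2\varpi+v\ge1$. Since $\eta\sqrt\e\gg\e$, the right side is negative there. Where $\varpi>1+4\e$, the right side is at most $1$, and $\phi\le e^{\mu\xi}N^{-1-4\e}$.

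Let $\sigma$ be the first time at which the bound in \eqref{E:long} fails or a particle reaches the upper boundary $x=\varpi-3\e$. Before $\sigma$ all particles lie in $\mathcal D$. Formula \eqref{E:ito} holds with $\cA+\frac12\Delta_\zeta$ in place of $\cA$, and deletions only decrease $\sum_i\phi$. The initial value and the drift of this sum are therefore both at most $e^{C\ell^2}N^{-4\e}$. Hence
\begin{equation}\label{E:outer}
\E\sum_i\phi\big(t\wedge\sigma,\xi_i,\zeta_i\big)\le e^{C\ell^2}N^{-4\e},\qquad t\le T.
\end{equation}
On the upper boundary $\phi\ge c\e N^{-3\e}$. As $\e L\gg\ell^2$, it follows that $\P(\sigma\le T)\to0$. So all particles lie within $o(1)$ of $\cE$.

By \eqref{E:outer} and Markov's inequality we also have, at any given time $t\le T$, with probability tending to $1$ and for all $y\ge0$,
\begin{equation}\label{E:count}
\#\Big\{i:\sqrt{(1-|z_i|^2)_+}-x_i\le y\Big\}\le N^{y+o(1)},
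\end{equation}
where $(x_i,z_i)$ now denote the rescaled coordinates. This gives the upper bound in \eqref{E:density}.

\subsection{The inner bound}

Fix a small $\delta>0$, and suppose that we have a cluster of $N^{y+o(1)}$ particles, where $2\delta\le y\le1$. Put
\[
W=(y-\delta)L,\qquad u^2=(y-\delta)^{-2}-1,\qquad\tau=\frac\delta{3u^2},\qquad t=\frac{\tau L^3}{\pi^2}.
\]
Since $u^2\ge2\delta$, we have $\tau\le1/6$. Let $z'\in H$ satisfy $|z'|\le u\tau$, and let $F$ be the unit ball around $z'L^2/\pi$. Then $e^{\theta_Wt}=N^{-u^2\tau/2+o(1)}$. The transverse probability is $N^{-|z'|^2/(2\tau)+o(1)}$, and so $\rho\ge N^{-\delta/3+o(1)}$. Thus Lemma \ref{L:cluster}(ii) applies. It yields a cluster of $N^{y-\delta/3+o(1)}$ descendants, each displaced by $z'+o(1)$ in the $z$ coordinate. Here $z'$ is any prescribed vector of length at most
\[
u\tau=\frac\delta3\cdot\frac{y-\delta}{\sqrt{1-(y-\delta)^2}}.
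\]

Now fix $(x,z)$ in the interior of $\cE$, and $y'$ with $x<y'<\sqrt{1-|z|^2}$. Start from $y=1$ and repeat the step above for as long as the new exponent is at least $y'$. As $\delta\to0$, the total displacement available converges to
\[
\int_{y'}^1\frac{y\,dy}{\sqrt{1-y^2}}=\sqrt{1-y'^2}>|z|.
\]
So for small $\delta$ we can choose displacements which add up to $z$.

The steps take a deterministic total time of order $L^3$, and we begin them so that they end at time $T$. Lemma \ref{L:cluster}(i) provides a starting cluster of $N^{1-o(1)}$ particles. By \eqref{E:count} at the starting time, most of these have transverse coordinate $o(1)$, and we keep only those. In the last step we use Lemma \ref{L:strip} with $x'=xL$ in place of $x'=\ell^2$. This is allowed when $\delta<y'-x$. We obtain, with probability tending to $1$, at least $N^{y'-x-o(1)}$ particles within $o(1)$ of $(x,z)$ at time $T$.

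Letting $y'$ increase to $\sqrt{1-|z|^2}$ gives the lower bound in \eqref{E:density}. Covering $\cE$ by finitely many small balls gives convergence in the Hausdorff distance.

It remains to change the origin. The leftmost particle has $x=o(1)$, by \eqref{E:long}. By the convergence just proved, the fittest particle has $x=1+o(1)$, and therefore $z=o(1)$. So the points $(x,z)$ differ uniformly by $o(1)$ from those of $\mathcal C_N$. This proves Theorem \ref{T:shape}. \qed

\begin{rmk}\label{R:short}
For every $c>0$ there is $c'>0$ such that, for any initial configuration and any $t\ge c(\log N)^3$, we have $\diam^\perp_t\ge c'(\log N)^2$ with probability tending to $1$. Indeed, the step above remains valid for any smaller fixed $\tau>0$. Take a cluster of $N^{1-o(1)}$ particles at a time $\tau c_N$ before $t$, and split it at its median in the direction $\lambda^\perp$. Then apply one step to each half, with $z'=u\tau\lambda^\perp$ for the upper half and $z'=-u\tau\lambda^\perp$ for the lower half.
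\end{rmk}

\end{document}
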